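\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Id}{\mathbb I}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bm}{\mathbf m}
\newcommand{\bq}{\mathbf q}
\newcommand{\bff}{\mathbf f}
\newcommand{\bS}{\mathbf S}
\newcommand{\bphi}{\boldsymbol\varphi}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title[Compressible fluids and undamped shells]{Compressible fluids interacting with an undamped shell\\ for adiabatic exponents $\gamma>3/2$}
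\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q30, 76N10, 74F10, 35J96}
\keywords{Compressible Navier--Stokes equations, Koiter shell, weak solution, moving boundary, pressure estimates}

\begin{abstract}
We consider an isentropic compressible viscous fluid in a three-dimensional domain which is partly bounded by a linearly elastic Koiter shell without damping. Breit and Schwarzacher constructed weak solutions for adiabatic exponents $\gamma>\frac{12}{7}$. We construct them for every $\gamma>\frac32$ and arbitrary data of finite energy, up to the first self-intersection. We also show that the pressure has higher integrability up to the moving boundary. For $(7+\sqrt{67})/12<\gamma\le\frac32$ we obtain a partial result: the fluid equations and the no-slip condition hold, and the only possible defect is an additional stress carried by the shell. This defect is absent when the wall is rigid.
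\end{abstract}

\maketitle

\section{Introduction}

A gas enclosed by a flexible wall acts on the wall mainly through its pressure. The energy bounds the pressure only in $L^1$. In the construction of weak solutions one therefore has to show that it does not concentrate on the wall, whose position is unknown and whose shape need not be Lipschitz. So far this step has required either damping in the wall or a stiffer pressure law than in the classical theory on fixed domains. We show that neither is needed.

\subsection{Motivation \& state of art}

On a fixed three-dimensional domain, weak solutions with pressure $a\varrho^\gamma$ were obtained by Lions \cite{Li} for $\gamma\ge\frac95$ and by Feireisl, Novotn\'y and Petzeltov\'a \cite{Fe,FNP} for $\gamma>\frac32$. Two recent preprints go below $\frac32$. Hong, Peng and Zhu \cite{HPZ} treat $\gamma>\frac43$ on the torus and remark that their method extends to $\R^3$ and to smooth bounded domains. Liu and Zhang \cite{LZ} treat $\gamma>\frac98$ on $\R^3$.

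Lengeler and R\r u\v zi\v cka \cite{LR} constructed weak solutions for an incompressible fluid coupled to a Koiter shell. The compressible problem was solved by Breit and Schwarzacher \cite{BS} for $\gamma>\frac{12}7$ (and for $\gamma>1$ in two dimensions). The same threshold appears for thermoelastic plates \cite{TW} and for slip conditions \cite{LMN}, where it is lowered to $\frac32$ only if the structure is damped. To our knowledge $\frac{12}7$ is still the best exponent for an undamped shell; see also the account in \cite{NM}. It excludes the monatomic gas, $\gamma=\frac53$.

\subsection{The model}

We use the model of \cite{BS}. Let $\Omega\subset\R^3$ be a smooth bounded domain with outer normal $\nu$. The shell occupies a compact, smoothly bounded part $M$ of $\partial\Omega$, and the remainder is rigid. The shell is clamped and moves in direction $\nu$. Its displacement $\eta$ is extended by zero to $\partial\Omega$, and the fluid fills the domain $\Omega_{\eta(t)}$ bounded by $\{y+\eta(t,y)\nu(y):y\in\partial\Omega\}$. On a time interval $I$ we solve
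\begin{equation}\label{eq:sys}
\begin{aligned}
\partial_t\varrho+\Div(\varrho\bu)&=0&&\text{in }I\times\Omega_\eta,\\
\partial_t(\varrho\bu)+\Div(\varrho\bu\otimes\bu)+a\nabla\varrho^\gamma&=\Div\bS+\varrho\bff&&\text{in }I\times\Omega_\eta,\\
\bu(t,y+\eta\nu)&=\partial_t\eta\,\nu&&\text{on }I\times\partial\Omega,\\
\partial_t^2\eta+K'(\eta)&=g+\nu\cdot\mathbf F&&\text{on }I\times M.
\end{aligned}
\end{equation}
Here $a>0$ and $\bS=\mu\nabla\bu+(\lambda+\mu)\Div\bu\,\Id$ with $\mu>0$, $\lambda+\frac23\mu>0$. The vector $\mathbf F$ is the traction $(a\varrho^\gamma\Id-\bS)\nu_\eta$ on the deformed boundary, pulled back to $M$. The linearized Koiter energy $K$ is a continuous and coercive quadratic form on $W^{2,2}_0(M)$.

The initial values of $(\eta,\partial_t\eta,\varrho,\varrho\bu)$ are $(\eta_0,\eta_1,\varrho_0,\bq_0)$. We assume that $\eta_0$ is admissible (see Subsection~\ref{ss:geom}), that $\bq_0=0$ where $\varrho_0=0$, and that
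\begin{equation}\label{eq:data}
\begin{gathered}
\eta_0\in W^{2,2}_0(M),\quad\eta_1\in L^2(M),\quad 0\le\varrho_0\in L^\gamma(\Omega_{\eta_0}),\quad|\bq_0|^2/\varrho_0\in L^1(\Omega_{\eta_0}),\\
\bff\in L^2(0,T;L^\infty(\R^3)),\quad g\in L^2((0,T)\times M).
\end{gathered}
\end{equation}
No compatibility between $\eta_1$ and $\bq_0$ is required. Weak solutions are defined by \ref{O1}--\ref{O3} in Subsection~\ref{ss:weak}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\gamma>\frac32$ and assume \eqref{eq:data}. Then \eqref{eq:sys} has a weak solution $(\eta,\varrho,\bu)$ on $I=(0,T_*)$, where $T_*<T$ only if the shell approaches a self-intersection. It satisfies
\begin{equation}\label{eq:energy}
\sup_I\bigg(\int_{\Omega_\eta}\big(\varrho|\bu|^2+\varrho^\gamma\big)+\int_M|\partial_t\eta|^2+K(\eta)\bigg)+\int_I\int_{\Omega_\eta}|\nabla\bu|^2\le c,
\end{equation}
where $c$ depends only on the data. Moreover, there is $\Theta=\Theta(\gamma)>0$ such that
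\begin{equation}\label{eq:global}
\int_0^{T_1}\int_{\Omega_\eta}\varrho^{\gamma+\Theta}<\infty\qquad\text{for all }T_1<T_*.
\end{equation}
\end{theorem}

Below $\frac32$ we obtain less. Put
\[
\gamma_0=\frac{7+\sqrt{67}}{12}=1.2654\ldots
\]

\begin{theorem}\label{thm:low}
Let $\gamma_0<\gamma\le\frac32$ and assume \eqref{eq:data}. There is a triple $(\eta,\varrho,\bu)$ on $I=(0,T_*)$, with $T_*$ as in Theorem~\ref{thm:main}, which satisfies \eqref{eq:energy}, \ref{O1} and \ref{O2}. It satisfies \ref{O3} with \eqref{eq:mom} replaced by
\begin{equation}\label{eq:defect}
\mathcal M(b,\bphi)+\int\nabla(b\nu):\mathrm d\mathfrak r=0.
\end{equation}
Here $\mathfrak r$ is a finite measure with values in the positive semidefinite matrices, carried by the moving boundary, and $b\nu$ is extended constantly along normal lines.
\end{theorem}

Taking $b=0$ in \eqref{eq:defect} shows that the Navier--Stokes equations hold exactly in the moving domain.

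\subsection{Mathematical significance \& novelties}

Following Kuku\v cka \cite{Ku}, concentration of the pressure is excluded in \cite{BS} by a test function built from the depth below the shell. Its time derivative equals $\partial_t\eta$ throughout a thin layer. This trace is only known to be in $L^p(M)$ for $p<4$, whereas the fluid velocity is in $L^p$ for $p<6$. The gap is the source of the exponent $\frac{12}7$.

We measure the depth from a copy of the shell which is mollified at essentially the thickness $h$ of the layer, in the spirit of a regularized distance \cite{Lb}. Passing from $L^4(M)$ to $L^6(M)$ then costs $h^{-1/6}$, and the thinness of the layer returns $h^{1/6}$. Thus the velocity of the layer is as integrable as that of the fluid. The resulting estimate has a rate, which gives \eqref{eq:global}. In \cite{BS} higher integrability was available only in the interior.

For $\gamma\le\frac32$ an interior estimate is needed as well. We test with the gradient of a Monge--Amp\`ere potential, an idea from Serre's compensated integrability \cite{Se}. Hong, Peng and Zhu \cite{HPZ} adapted this idea to viscous flow by barycentric transport with a stationary background density, and they exploit the same sign of the inertial terms as we do. We add two ingredients. A \emph{large} background makes the viscous term cheaper, and an average with variable radius localizes the test function without destroying the sign. Both allow us to work with the classical smooth Monge--Amp\`ere equation.

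The final compactness argument is that of Lions and Feireisl. We use it in the form found by Liu and Zhang \cite{LZ}, which needs only a fractional bound for the momentum.

\subsection{Outline of the paper}

Section~\ref{sec:pre} contains the geometry and the approximate solutions, which we take from \cite{BS}. The estimate at the moving boundary is proved in Section~\ref{sec:bdry} and the interior estimates in Section~\ref{sec:int}. In Section~\ref{sec:lim} we pass to the limit. Subsection~\ref{ss:morrey} is not needed for Theorem~\ref{thm:main}.

\begin{remark}
One would like to have Theorem~\ref{thm:main} for all $\gamma>1$. We do not prove this, and we do not know whether $\mathfrak r$ vanishes for any $\gamma\le\frac32$. In that range the energy bounds allow kinetic energy of order one in a ball of radius $h$ touching the shell. A test function directed along the normal of the mollified shell $\eta^h$ gives the leading convective term a sign, but leaves an error $h|\nabla^2\eta^h|\,\varrho|\bu|^2$. The $W^{2,2}$-bound makes $h|\nabla^2\eta^h|$ bounded, not small. This explains where the method stops. It is not a counterexample.
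\end{remark}

\begin{remark}
If $M=\emptyset$, then $b=0$ and the defect in \eqref{eq:defect} is absent. With the approximations of \cite{FNP} in place of Theorem~\ref{thm:BS}, the proof gives renormalized weak solutions with bounded energy in smooth bounded domains with no-slip condition for all $\gamma>\gamma_0$. This range is larger than the one announced for bounded domains in \cite{HPZ}, and smaller than the whole-space range of \cite{LZ}.
\end{remark}

\section{Preliminaries}\label{sec:pre}

\subsection{Geometry}\label{ss:geom}

Let $\Lambda(y,s)=y+s\nu(y)$ for $y\in\partial\Omega$ and $s\in\R$. We call $\zeta\in C(\partial\Omega)$ \emph{admissible} if the image of its graph under $\Lambda$ bounds a bounded domain $\Omega_\zeta$ and, for some $\ell>0$, the map $\Lambda$ is a diffeomorphism from $\{|s-\zeta(y)|<\ell\}$ onto a set $U$ with
\[
U\cap\Omega_\zeta=\Lambda(\{\zeta-\ell<s<\zeta\}).
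\]
This is an open condition in $C(\partial\Omega)$. We say that the shell \emph{approaches a self-intersection} at $T_*$ if $\eta(t)$ converges to a non-admissible function as $t\to T_*$. This includes the degeneration of the normal coordinates, which also stops the continuation in \cite[Section~7.4]{BS}.

In $U$ we write $x=\Lambda(y(x),s(x))$ and $\nu(x)=\nu(y(x))$. Since $\nu=\partial_s\Lambda$, we have
\begin{equation}\label{eq:nu}
\nu\cdot\nabla s=1,\qquad(\nu\cdot\nabla)y=0.
\end{equation}
The boundary layer of thickness $h$ is $L_h(\zeta)=\Lambda(\{\zeta-h<s<\zeta\})$.

\subsection{Weak solutions}\label{ss:weak}

Functions on $\Omega_\eta$, including $\nabla\bu$, are extended by zero unless stated otherwise. A weak solution on $I=(0,T_*)$ is a triple with the following properties.
\begin{enumerate}[label=(O\arabic*)]
\item\label{O1} The left-hand side of \eqref{eq:energy} is finite, $\eta(0)=\eta_0$, and $\eta(t)\in W^{2,2}_0(M)$ is admissible for $t<T_*$. Moreover, $0\le\varrho\in C_w([0,T_*);L^\gamma(\R^3))$, and for a.e.\ $t$ we have $\bu\in W^{1,2}(\Omega_\eta)$ with trace $\partial_t\eta\,\nu$.
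\item\label{O2} Set $(\varrho,\bu)=(\varrho_0,0)$ for $t<0$. Then
\begin{equation}\label{eq:ren}
\partial_t\theta(\varrho)+\Div(\theta(\varrho)\bu)+\big(\varrho\theta'(\varrho)-\theta(\varrho)\big)\Div\bu=0\quad\text{in }\mathcal D'((-1,T_*)\times\R^3)
\end{equation}
for $\theta(z)=z$, and for all $\theta\in C^1([0,\infty))$ with $\theta(0)=0$ and $\theta'(z)=0$ for large $z$.
\item\label{O3} Let $b\in C_c^\infty([0,T_*)\times\operatorname{int}M)$. Let $\bphi$ be Lipschitz on $[0,T_*)\times\R^3$, vanish for $t$ near $T_*$, and satisfy $\bphi(t,y+\eta\nu)=b\nu$ on $\partial\Omega$. Then
\begin{equation}\label{eq:mom}
\mathcal M(b,\bphi)=0,
\end{equation}
where
\begin{align*}
\mathcal M(b,\bphi)={}&\int_I\int_{\Omega_\eta}\Big(\varrho\bu\cdot\partial_t\bphi+(\varrho\bu\otimes\bu+a\varrho^\gamma\Id-\bS):\nabla\bphi+\varrho\bff\cdot\bphi\Big)\\
&+\int_I\Big(\int_M(\partial_t\eta\,\partial_tb+gb)-\langle K'(\eta),b\rangle\Big)+\int_{\Omega_{\eta_0}}\bq_0\cdot\bphi(0)+\int_M\eta_1b(0).
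\end{align*}
\end{enumerate}
This is the formulation of \cite[Section~7]{BS}, with Lipschitz instead of smooth $\bphi$.

\subsection{The system with artificial pressure}

Fix a large $\beta>\max\{4,\gamma\}$ and put $P_\delta=a\varrho_\delta^\gamma+\delta\varrho_\delta^\beta$. The following is \cite[Theorem~6.1]{BS}, combined with the continuation procedure of \cite[Section~7.4]{BS}. It does not require $\gamma>\frac{12}7$.

\begin{theorem}[Breit and Schwarzacher]\label{thm:BS}
Let $\gamma>1$ and $\delta>0$. In addition to \eqref{eq:data}, let $\varrho_0>0$, $\bq_0$ and $\eta_1$ be smooth, with $\bq_0/\varrho_0=\eta_1\nu$ on $\partial\Omega_{\eta_0}$. Then there is a triple $(\eta_\delta,\varrho_\delta,\bu_\delta)$ on $(0,T_\delta)$ which satisfies \ref{O1}, equation \eqref{eq:ren} for $\theta(z)=z$, and \ref{O3} for smooth $\bphi$ with $P_\delta$ in place of $a\varrho^\gamma$. We have $T_\delta<T$ only if the shell approaches a self-intersection. Estimate \eqref{eq:energy} holds with $\varrho^\gamma$ replaced by $P_\delta$. Its constant is controlled by the norms in \eqref{eq:data} and by $\delta\int\varrho_0^\beta$, independently of $\delta$.
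\end{theorem}

We apply this to regularized data. Choose smooth $\varrho_{0,\delta}>0$ with $\varrho_{0,\delta}\to\varrho_0$ in $L^\gamma(\Omega_{\eta_0})$ and $\delta\int\varrho_{0,\delta}^\beta\to0$. Choose smooth, compactly supported $\eta_{1,\delta}\to\eta_1$ in $L^2(M)$ and $\mathbf w_\delta\to\bq_0/\sqrt{\varrho_0}$ in $L^2(\Omega_{\eta_0})$. Put
\[
\bq_{0,\delta}=\sqrt{\varrho_{0,\delta}}\,\mathbf w_\delta+\varrho_{0,\delta}\,\omega_\delta\,\eta_{1,\delta}(y(x))\,\nu ,
\]
where $\omega_\delta$ is a smooth cut-off equal to one near $\partial\Omega_{\eta_0}$. If its support is thin enough, then $\bq_{0,\delta}/\sqrt{\varrho_{0,\delta}}\to\bq_0/\sqrt{\varrho_0}$ in $L^2$. Hence $\bq_{0,\delta}\to\bq_0$ in $L^1$, and the energy estimate is uniform in $\delta$. We write $\bm_\delta=\varrho_\delta\bu_\delta$, and we pass to subsequences without comment.

\subsection{Convergence on variable domains}\label{ss:conv}

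Set $\eta_\delta(t)=\eta_\delta(T_\delta)$ for $t>T_\delta$. By the energy estimate, $\eta_\delta$ is bounded in $L^\infty(0,T;C^\kappa(\partial\Omega))$ for all $\kappa<1$. The inequality $\|\zeta\|_\infty^2\le c\|\zeta\|_2\|\zeta\|_{W^{2,2}}$ shows that it is also bounded in $C^{1/2}([0,T]\times\partial\Omega)$. Thus $\eta_\delta\to\eta$ uniformly.

Let $T_*$ be the first time at which $\eta(t)$ is not admissible, or $T_*=T$ if there is none. Fix $T_1<T_*$. Since admissibility is open, $T_\delta>T_1$ for small $\delta$. Moreover, $[0,T_1]$ is covered by finitely many relatively open intervals $J$ with the following property. There are a smooth $\zeta$ and $\ell>0$ such that $\Lambda$ provides coordinates on $U=\Lambda(\{|s-\zeta|<4\ell\})$ as in Subsection~\ref{ss:geom}, and $|\eta_\delta-\zeta|\le\ell$ on $J\times\partial\Omega$ for small $\delta$. We call $J$ a \emph{chart}, and fix $\omega\in C_c^\infty(U;[0,1])$ with $\omega=1$ where $|s-\zeta|\le2\ell$.

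From now on $\delta$ is small, and constants may depend on $T_1$ but not on $\delta$. We write $Q=\{(t,x):0<t<T_1,\ x\in\Omega_{\eta(t)}\}$ and define $Q_\delta$ in the same way. Every compact subset of $Q$ lies in $Q_\delta$ for small $\delta$. The next lemma is essentially in \cite{LR,BS}.

\begin{lemma}\label{lem:sob}
Let $p_1<6$ and $p_2<4$. For a.e.\ $t\in(0,T_1)$,
\[
\|\bu_\delta\|_{L^{p_1}(\Omega_{\eta_\delta})}+\|\partial_t\eta_\delta\|_{L^{p_2}(M)}\le c\big(1+\|\nabla\bu_\delta\|_{L^2(\Omega_{\eta_\delta})}\big).
\]
For every $p<2$, the function $\bu_\delta$ has an extension which is bounded in $L^2(0,T_1;W^{1,p}(\R^3))$.
\end{lemma}

\begin{proof}
In a chart put $\bv_\delta(y,\tau)=\bu_\delta(\Lambda(y,\eta_\delta(y)-\tau))$ for $0<\tau<3\ell$. This change of variables has Jacobian comparable to one, and $|\nabla\bv_\delta|\le c(1+|\nabla\eta_\delta|)|\nabla\bu_\delta|$. The gradient $\nabla\eta_\delta$ is bounded in every $L^q$ with $q<\infty$, and $\bv_\delta(\cdot,0)=\partial_t\eta_\delta\nu$ is bounded in $L^2$. Hence
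\[
\|\bv_\delta\|_{W^{1,p}}\le c(1+\|\nabla\bu_\delta\|_2)\qquad\text{for }p<2.
\]
The Sobolev and trace theorems on $\partial\Omega\times(0,3\ell)$ give the claim near the boundary. The rest of $\Omega_{\eta_\delta}$ lies in a fixed smooth subdomain which overlaps this layer, and there we use the Sobolev--Poincar\'e inequality. For the extension, reflect $\bv_\delta$ in $\tau$, cut off, and use a partition of unity in time.
\end{proof}

We may therefore assume that $\bu_\delta\rightharpoonup\bu$ and $\nabla\bu_\delta\rightharpoonup\nabla\bu$ in $L^2$, and that $\eta_\delta$ converges weakly$^*$ in its energy space. Since $\eta_\delta\to\eta$ uniformly, the weak limit of $\bv_\delta$ in $L^2_tW^{1,p}$ is $\bu(\Lambda(y,\eta-\tau))$. So $\bu$ has trace $\partial_t\eta\,\nu$, and it has an extension as in Lemma~\ref{lem:sob}.

The continuity equation gives $\varrho_\delta\to\varrho$ in $C_w([0,T_1];L^\gamma(\R^3))$. As $\gamma>\frac65$, this convergence is strong in $C([0,T_1];H^{-1})$. Thus $\bm_\delta$, which is bounded in $L^\infty_tL^{2\gamma/(\gamma+1)}_x$, converges weakly$^*$ to $\bm=\varrho\bu$, and the limit satisfies the continuity equation. Lower semicontinuity gives \eqref{eq:energy}, with a constant independent of $T_1$. Hence \ref{O1} holds.

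Finally, $\varrho_\delta\in L^\infty_tL^\beta_x$ and the extended velocity lies in $L^2_tW^{1,p}_x$. So $(\varrho_\delta,\bu_\delta)$ satisfies \eqref{eq:ren} for all the indicated $\theta$, by the DiPerna--Lions commutator lemma \cite{DL}.

\section{Equiintegrability at the moving boundary}\label{sec:bdry}

\begin{proposition}\label{prop:bdry}
Let $\gamma>\frac32$ and $0<\alpha<\min\{\frac12,\frac23-\frac1\gamma\}$. There are $c,h_0>0$ such that
\[
\int_0^{T_1}\int_{L_h(\eta_\delta)}\big(P_\delta+\varrho_\delta|\bu_\delta|^2\big)\le c\,h^\alpha\qquad\text{for all }h\le h_0.
\]
\end{proposition}

\begin{proof}
We work in a chart $J$ and drop the index $\delta$. The numbers $\varepsilon\in(0,1)$, $p_1<6$ and $p_2<4$ will be chosen close to $0$, $6$ and $4$. Since $|L_h|\le ch$, H\"older's inequality and Lemma~\ref{lem:sob} give
\begin{equation}\label{eq:kin}
\int_J\int_{L_h}\varrho|\bu|^2\le c\,h^{1-\frac1\gamma-\frac2{p_1}}.
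\end{equation}
The exponent tends to $\frac23-\frac1\gamma$ as $p_1\to6$. It remains to treat the pressure.

Let $\eta^h$ be the spatial mollification of $\eta$ with radius $h^{1+\varepsilon}$, defined by local coordinates and a partition of unity on $\partial\Omega$. We use the $C^{1-\varepsilon/2}$-bound for $\eta$, the inequality $(1+\varepsilon)(1-\frac\varepsilon2)>1$, and Young's convolution inequality in two dimensions. For small $h$ they give
\begin{equation}\label{eq:moll}
|\eta-\eta^h|\le h,\qquad|\nabla\eta^h|\le ch^{-\varepsilon},\qquad\|\partial_t\eta^h\|_{L^6}\le c\,h^{-2(1+\varepsilon)(\frac1{p_2}-\frac16)}\|\partial_t\eta\|_{L^{p_2}}.
\end{equation}
Put $d=\eta(t,y(x))-s(x)$ and $d_h=\eta^h(t,y(x))-s(x)$, so that $|d-d_h|\le h$. Take a smooth nondecreasing $\psi$ which vanishes on $(-\infty,2]$, has derivative one on $[3,9]$, and is constant on $[10,\infty)$. Define
\[
\bphi=-h\,\psi(d_h/h)\,\omega\,\nu .
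\]
This function is Lipschitz and vanishes for $d\le h$. The factor $\psi'(d_h/h)$ is supported in the closure of $L_{11h}$, where $\omega=1$, and it equals one for $4h\le d\le8h$. By \eqref{eq:nu} we have $\nu\cdot\nabla d_h=-1$. Therefore, almost everywhere,
\begin{gather*}
\Div\bphi\ge\mathbf 1_{\{4h\le d\le8h\}}-ch,\qquad|\bphi|\le ch,\\
|\nabla\bphi|\le ch^{-\varepsilon}\mathbf 1_{L_{11h}}+ch,\qquad|\partial_t\bphi|\le c|\partial_t\eta^h|\mathbf 1_{L_{11h}}.
\end{gather*}

Test the momentum equation with $(0,\vartheta\bphi)$, where $\vartheta\in C_c^\infty(\operatorname{int}J;[0,1])$ and $\|\vartheta'\|_{L^1}\le2$. This is allowed by mollification, because $\vartheta\bphi$ has compact support in $Q_\delta$ and all fluxes are integrable. Letting $\vartheta\to1$ we obtain
\begin{equation}\label{eq:layer}
\int_J\int_{\{4h\le d\le8h\}}P\le ch+ch^{-\varepsilon}\int_J\int_{L_{11h}}\big(\varrho|\bu|^2+|\nabla\bu|\big)+c\int_J\int_{L_{11h}}\varrho|\bu||\partial_t\eta^h|.
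\end{equation}
The first integral on the right is bounded by \eqref{eq:kin} and by $\int_J\int_{L_{11h}}|\nabla\bu|\le ch^{1/2}$.

For the last one, note that $\partial_t\eta^h$ is constant along normal lines. So \eqref{eq:moll} gives
\[
\|\partial_t\eta^h\|_{L^6(L_{11h})}\le c\,h^{e}\|\partial_t\eta\|_{L^{p_2}(M)},\qquad e=\frac16-2(1+\varepsilon)\Big(\frac1{p_2}-\frac16\Big),
\]
and $e\to0$ as $(\varepsilon,p_2)\to(0,4)$. By H\"older's inequality and Lemma~\ref{lem:sob},
\[
\int_J\int_{L_{11h}}\varrho|\bu||\partial_t\eta^h|\le c\,h^{1-\frac1\gamma-\frac1{p_1}-\frac16+e}\int_J\|\varrho\|_\gamma\|\bu\|_{p_1}\|\partial_t\eta\|_{p_2}\le c\,h^{\frac56-\frac1\gamma-\frac1{p_1}+e}.
\]
Again the exponent tends to $\frac23-\frac1\gamma$. For a suitable choice of the parameters, the right-hand side of \eqref{eq:layer} is thus at most $ch^\alpha$. Replace $h$ by $2^{-j}h/8$ and sum over $j\ge0$.
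\end{proof}

\section{Interior estimates}\label{sec:int}

\subsection{A Morrey bound for the density}\label{ss:morrey}

We use the following classical result \cite{YL,CE}. If $w>0$ is smooth on $\T^3=\R^3/\mathbb Z^3$ and has mean one, there is a unique smooth periodic $\Phi$ with mean zero such that
\begin{equation}\label{eq:MA}
H:=\Id+\nabla^2\Phi>0,\qquad\det H=w.
\end{equation}
By the implicit function theorem, $w\mapsto\Phi$ is $C^1$ from $C^{j,1/2}$ to $C^{j+2,1/2}$. Periodicity and $\partial_i^2\Phi\ge-1$ imply $|\partial_i\Phi|\le1$.

\begin{proposition}\label{prop:morrey}
Let $1<\gamma\le2$. Let $B_1\Subset B_2$ be balls and $J$ an interval with $J\times B_2\Subset Q$. Put
\[
q=\gamma+\frac13,\qquad d_*=3-\frac1q\Big(3+\frac1{4\gamma}\Big).
\]
Then, for $0<r<1$,
\[
\int_J\Big(\sup_D\int_D\varrho_\delta\Big)^q\dd t\le c\,r^{qd_*},
\]
where the supremum is taken over all balls $D\subset B_1$ of radius $r/8$.
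\end{proposition}

Note that $d_*>1$ if and only if $24\gamma^2-28\gamma-3>0$, that is, $\gamma>\gamma_0$.

\begin{proof}
We drop the index $\delta$. Constants do not depend on $r$.

\emph{Step 1: Transfer to the torus.} Let $k$ be the convolution of $\mathbf 1_{[-1/2,1/2]^3}$ with a standard mollifier of radius $\frac14$. Then $0\le k\le1$, $k=1$ on $B(0,\frac14)$, $\supp k\subset B(0,2)$, and $\sum_{n\in\mathbb Z^3}k(\cdot+n)=1$. Fix a smooth $R_0:\R^3\to[0,1]$ which vanishes on $B_1$ and equals one outside a compact subset of $B_2$. Put
\[
R=r+(1-r)R_0,\qquad Z(x,z)=x+R(x)z.
\]
For a periodic function $F$ define
\[
\cK F(x)=\int_{\R^3}F(Z(x,z))k(z)\dd z=\int_{\T^3}\cK(x,X)F(X)\dd X.
\]
The kernel is $\cK(x,X)=\sum_nR(x)^{-3}k((X+n-x)/R(x))$. It has integral one in $X$, and it is identically one where $R=1$. Moreover,
\begin{equation}\label{eq:schur}
\sup_X\int_{B_2}\cK(x,X)\dd x\le c.
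\end{equation}
Indeed, $R\ge0$ has bounded second derivatives, so $\sqrt R$ is uniformly Lipschitz. Hence $|x-x'|\le2R(x)$ implies that $R(x')$ is comparable to $R(x)$, provided $R(x)$ is below a fixed constant. For larger $R(x)$ the kernel is bounded.

Put $\bv(x,z)=D_xZ\,\bu=\bu+(\bu\cdot\nabla R)z$. Define $\tilde\varrho$ and $\tilde\bm$ on $\T^3$ by
\[
\int_{\T^3}\tilde\varrho F=\iint\varrho\,F(Z)\,k\dd z\dd x,\qquad\int_{\T^3}\tilde\bm\cdot\mathbf G=\iint\varrho\,\bv\cdot\mathbf G(Z)\,k\dd z\dd x.
\]
For fixed $r$, both belong to $L^\infty(J;C^j(\T^3))$ for every $j$. Testing the continuity equation with $\cK F$ gives $\partial_t\tilde\varrho+\Div\tilde\bm=0$. The mean of $\tilde\varrho$ is the constant total mass $m_0$. By \eqref{eq:schur} and Jensen's inequality, $\|\tilde\varrho\|_{L^\gamma(\T^3)}\le c$.

Let $N=r^{-3/(4\gamma)}$, and let $\Phi(t)$ solve \eqref{eq:MA} with
\[
w=\frac{N+\tilde\varrho}{N+m_0}.
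\]
Then $\Psi=\cK\Phi$ is smooth in $x$, Lipschitz in $t$, and compactly supported in $B_2$. The chain rule and the bound for $\nabla\Phi$ give
\begin{equation}\label{eq:hess}
|\nabla\Psi|\le c,\qquad\Big|\nabla^2\Psi-\int D_xZ^{\mathsf T}H(Z)\,D_xZ\;k\dd z\Big|\le c.
\end{equation}

\emph{Step 2: The inertial terms.} Put $\mathbf a=\nabla\partial_t\Phi$. The cofactor matrix $wH^{-1}$ is divergence free, so differentiating \eqref{eq:MA} in time yields
\[
\Div\big((N+\tilde\varrho)H^{-1}\mathbf a+\tilde\bm\big)=0.
\]
Multiplying by $\partial_t\Phi$ gives $\int\tilde\bm\cdot\mathbf a=-\int(N+\tilde\varrho)H^{-1}\mathbf a\cdot\mathbf a$. Therefore
\begin{align*}
\int\bm\cdot\partial_t\nabla\Psi&=\int_{\T^3}\tilde\bm\cdot\mathbf a=\int_{\T^3}\big(2\tilde\bm\cdot\mathbf a+(N+\tilde\varrho)H^{-1}\mathbf a\cdot\mathbf a\big)\\
&\ge\iint\varrho\,\big(2\bv\cdot\mathbf a(Z)+(H^{-1}\mathbf a\cdot\mathbf a)(Z)\big)k\ge-\iint\varrho\,H(Z)\bv\cdot\bv\;k.
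\end{align*}
Together with \eqref{eq:hess} this shows
\begin{equation}\label{eq:inertia}
\int\big(\bm\cdot\partial_t\nabla\Psi+\varrho\bu\otimes\bu:\nabla^2\Psi\big)\ge-c\int\varrho|\bu|^2\ge-c.
\end{equation}

\emph{Step 3: The viscous term.} Let $e=(\tr H-6)_+$ and $E=\int_{\T^3}e$. We have $\tr H\ge3w^{1/3}$, $\int\tr H=3$ and $\int w=1$. Put $W(w)=2+w-3w^{1/3}$. Then
\[
\int_{\T^3}(\tr H-3w^{1/3})=\int_{\T^3}W(w),\qquad(3w^{1/3}-6)_+\le W(w)\le c|w-1|^\gamma,
\]
where the last inequality uses $1\le\gamma\le2$. Since $|w-1|\le|\tilde\varrho-m_0|/N$, it follows that
\[
E\le2\int_{\T^3}W(w)\le cN^{-\gamma}.
\]

On $\R^3$, $\tr H$ is the Laplacian of the convex function $|X|^2/2+\Phi$. The divergence theorem and the monotonicity of radial derivatives show that $\tau\mapsto\tau^{-2}\int_{B(x,\tau)}\tr H$ is nondecreasing. Choose $\tau=\max\{2R(x),E^{1/3}\}$, which is at most $2$ because $E\le3$. Then
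\[
\cK e(x)\le R^{-3}\int_{B(x,2R)}\tr H\le\frac c{R\tau^2}(\tau^3+E)\le c\Big(1+\frac{E^{1/3}}r\Big).
\]
By \eqref{eq:hess} we have $|\nabla^2\Psi|\le c(1+\cK e)$, and \eqref{eq:schur} gives $\int_{B_2}\cK e\le cE$. Hence, by the choice of $N$,
\begin{equation}\label{eq:L2}
\int|\nabla^2\Psi|^2\le c\big(1+E^{4/3}/r\big)\le c\big(1+N^{-4\gamma/3}/r\big)\le c.
\end{equation}

\emph{Step 4: The pressure.} By \eqref{eq:hess}, $\Delta\Psi\ge-c$ everywhere. On $B_1$ the radius $R$ is constant, so there $\Delta\Psi=\cK(\tr H)-3\ge3\cK(w^{1/3})-3$. Test the momentum equation with $\vartheta\nabla\Psi$, where $\vartheta$ is a time cut-off as in Section~\ref{sec:bdry}. Using \eqref{eq:inertia} and \eqref{eq:L2} we find
\[
\int_J\int_{B_1}P\,\cK(w^{1/3})\le c.
\]
Let $D\subset B_1$ have radius $r/8$, and let $\varrho_D$ be the mean of $\varrho$ over $D$. Since $k=1$ on $B(0,\frac14)$, we have $\tilde\varrho\ge c^{-1}\varrho_D$ on $D$. For the same reason $\cK(w^{1/3})\ge c^{-1}(\varrho_D/N)^{1/3}$ on $D$. Also $\int_DP\ge a|D|\varrho_D^\gamma$. Thus
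\[
\int_J\sup_D\varrho_D^{\,q}\dd t\le c\,r^{-3}N^{1/3}=c\,r^{-3-\frac1{4\gamma}},
\]
which is the claim.
\end{proof}

\subsection{A fractional bound for the momentum}

From now on $\gamma>\gamma_0$.

\begin{lemma}\label{lem:frac}
There is $\sigma=\sigma(\gamma)\in(0,\frac12)$ such that $\chi\bm_\delta$ is bounded in $L^2(0,T_1;H^{\sigma-1}(\R^3))$ for every $\chi\in C_c^\infty(Q)$. If $\gamma>\frac32$, the bound is uniform over all measurable $\chi$ with $|\chi|\le1$.
\end{lemma}

\begin{proof}
The Bessel kernel of order $2-2\sigma$ is positive and bounded by $c|x|^{-1-2\sigma}$. Moreover,
\[
2|\bm_\delta(x)||\bm_\delta(x')|\le\varrho_\delta(x)\varrho_\delta(x')\big(|\bu_\delta(x)|^2+|\bu_\delta(x')|^2\big).
\]
For $|\chi|\le1$ this gives
\[
\|\chi\bm_\delta\|_{H^{\sigma-1}}^2\le c\,V(t)\int\varrho_\delta|\bu_\delta|^2,\qquad V(t)=\sup_x\int\frac{|\chi|\varrho_\delta(t,x')}{|x-x'|^{1+2\sigma}}\dd x'.
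\]
If $\gamma>\frac32$, choose $1+2\sigma<3-\frac3\gamma$. Then $V$ is bounded by H\"older's inequality.

If $\gamma\le\frac32$, choose $1+2\sigma<d_*$. By a partition of unity we may assume $\supp\chi\Subset J\times B_1$ as in Proposition~\ref{prop:morrey}. A dyadic decomposition gives
\[
\|V\|_{L^q(J)}\le c+c\sum_{j\ge0}2^{j(1+2\sigma-d_*)}\le c.\qedhere
\]
\end{proof}

We shall use the following fact. If $m\in L^1\cap H^{-1}$, $v\in H^1$ and $mv\in L^1$, then the duality pairing of $m$ and $v$ equals $\int mv$. For bounded $v$ this follows by mollification, and in general by truncating $v$.

\subsection{Higher integrability of the pressure}

Put $p=6/\sigma$ and $\cR=\nabla^2\Delta^{-1}$ on $\R^3$. Write
\[
([\bv,\cR]F)_i=\sum_j\big(v_j\cR_{ij}F-\cR_{ij}(v_jF)\big).
\]
For $\bv\in H^1$, $F\in L^p$ and $G$ supported in a fixed ball we have
\begin{equation}\label{eq:comm}
\|[\bv,\cR]F\|_{H^{1-\sigma/2}}\le c\|\bv\|_{H^1}\|F\|_p,\qquad\|\nabla\Delta^{-1}G\|_{H^{1-\sigma/2}}\le c\|G\|_{\frac{2p}{p+2}}.
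\end{equation}
The first inequality is the Coifman--Meyer commutator estimate in the form \cite[Theorem~10.28]{FN}. The second is Sobolev's embedding. The next identity is taken from \cite{LZ}, and we include a proof.

\begin{lemma}\label{lem:test}
Let $(\varrho,\bu,P)$ solve the momentum equation with pressure $P$ in an open set $\mathcal O\subset\R^4$. Assume that, locally, $\varrho,\varrho|\bu|^2,P\in L^\infty_tL^1_x$ and $\bu\in L^2_tH^1_x$. Let $\chi,\tilde\chi\in C_c^\infty(\mathcal O)$ with $\tilde\chi=1$ on $\supp\chi$, and suppose $\chi\bm\in L^2_tH^{\sigma-1}_x$. Let $F\in L^\infty$ and $G\in L^2$ vanish outside $\supp\chi$ and satisfy $\partial_tF+\Div(F\bu)=G$. Then
\begin{equation}\label{eq:test}
\begin{aligned}
\iint\chi\,(PF-\bS:\cR F)={}&-\int\big\langle\chi\bm,\,[\tilde\chi\bu,\cR]F+\nabla\Delta^{-1}G\big\rangle\dd t\\
&-\iint\big(\bm\,\partial_t\chi+(\varrho\bu\otimes\bu+P\Id-\bS)\nabla\chi+\chi\varrho\bff\big)\cdot\nabla\Delta^{-1}F.
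\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $F^\varepsilon$ be a spatial mollification, put $\bv=\tilde\chi\bu$, and test with $\chi\nabla\Delta^{-1}F^\varepsilon$. This gives \eqref{eq:test} for $F^\varepsilon$ and $G^\varepsilon$, with the additional term
\[
-\int\langle\chi\bm,\cR\,\mathbf e^\varepsilon\rangle\dd t,\qquad\mathbf e^\varepsilon=\bv F^\varepsilon-(\bv F)^\varepsilon.
\]
The bound $\|\bv-\bv(\cdot-z)\|_2\le|z|\|\nabla\bv\|_2$ yields
\[
\varepsilon^{-1}\|\mathbf e^\varepsilon\|_2+\|\nabla\mathbf e^\varepsilon\|_2\le c\|F\|_\infty\|\nabla\bv\|_2.
\]
Hence $\mathbf e^\varepsilon\to0$ in $L^2_tH^{1-\sigma}_x$, and the additional term vanishes in the limit. The other terms converge by \eqref{eq:comm} and dominated convergence.
\end{proof}

By \eqref{eq:ren}, the lemma applies to the approximate solutions with
\begin{equation}\label{eq:FG}
F_\delta=\chi\theta(\varrho_\delta),\qquad G_\delta=\theta(\varrho_\delta)(\partial_t\chi+\bu_\delta\cdot\nabla\chi)+\chi\big(\theta(\varrho_\delta)-\varrho_\delta\theta'(\varrho_\delta)\big)\Div\bu_\delta.
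\end{equation}
Let $T_k(z)=k\mathsf T(z/k)$, where $\mathsf T$ is smooth and concave, $\mathsf T(z)=z$ for $z\le1$, and $\mathsf T(z)=2$ for $z\ge3$. Then $0\le zT_k'(z)\le T_k(z)\le z$.

\begin{proposition}\label{prop:higher}
Let $\Theta_0=\gamma/p$. Then $P_\delta\varrho_\delta^{\Theta_0}$ is bounded in $L^1$ on compact subsets of $Q$. If $\gamma>\frac32$, there is $\Theta=\Theta(\gamma)>0$ such that $\int_{Q_\delta}P_\delta\varrho_\delta^\Theta\le c$.
\end{proposition}

\begin{proof}
Take $0\le\chi,\tilde\chi\le1$ and $\theta=(1+T_k)^{\Theta_0}-1$ in \eqref{eq:FG}. We have $\theta+z\theta'\le c(1+z)^{\Theta_0}$ uniformly in $k$. So $F_\delta$ is bounded in $L^\infty_tL^p_x$, and $\nabla\Delta^{-1}F_\delta$ is bounded in $L^\infty$. The norm of $G_\delta$ in $L^2_tL^{2p/(p+2)}_x$ is at most $c(1+\|\nabla_{t,x}\chi\|_\infty)$. Using \eqref{eq:comm} in \eqref{eq:test} and letting $k\to\infty$ gives
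\begin{equation}\label{eq:loc}
\iint\chi^2P_\delta\varrho_\delta^{\Theta_0}\le c\big(1+\|\chi\bm_\delta\|_{L^2H^{\sigma-1}}\big)\big(1+\|\nabla_{t,x}\chi\|_\infty+\|\nabla\tilde\chi\|_\infty\big).
\end{equation}
With Lemma~\ref{lem:frac} this proves the first claim.

Now let $\gamma>\frac32$. Choose $\chi,\tilde\chi\in C_c^\infty(Q_\delta)$ with gradients at most $c/h$, such that $\chi=1$ at space-time distance more than $h$ from $\partial Q_\delta$. Then the right-hand side of \eqref{eq:loc} is at most $c/h$. By the $C^{1/2}$-bound for $\eta_\delta$, every other point of $Q_\delta$ satisfies $t\le h$, or $t\ge T_1-h$, or $x\in L_{c\sqrt h}(\eta_\delta(t))$. Proposition~\ref{prop:bdry} therefore gives
\[
\int_{Q_\delta\cap\{\varrho_\delta>k\}}P_\delta\le c\big(h^{\alpha/2}+h^{-1}k^{-\Theta_0}\big).
\]
Take $h=k^{-\Theta_0/2}$ and sum over dyadic $k$. This proves the second claim for $\Theta<\alpha\Theta_0/4$.
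\end{proof}

\section{The vanishing artificial pressure limit}\label{sec:lim}

Bars denote weak limits. By Proposition~\ref{prop:higher}, $\delta\varrho_\delta^\beta\to0$ and $P_\delta\rightharpoonup a\overline{\varrho^\gamma}$ in $L^1_{\rm loc}(Q)$.

Let $\chi\in C_c^\infty(Q)$. The momentum equation bounds $\partial_t(\chi\bm_\delta)$ in $L^2_tH^{-3}_x$. By Lemma~\ref{lem:frac} and the Aubin--Lions lemma,
\begin{equation}\label{eq:mstrong}
\chi\bm_\delta\to\chi\bm\quad\text{in }L^2_tH^{\sigma/2-1}_x.
\end{equation}
Pairing with $\bu_\delta$ shows that $\varrho_\delta\bu_\delta\otimes\bu_\delta\to\varrho\bu\otimes\bu$ weakly$^*$ as measures in $Q$. Thus the momentum equation holds in $\mathcal D'(Q)$ with pressure $a\overline{\varrho^\gamma}$. It remains to identify this pressure and to recover the equation of the shell.

\subsection{The effective viscous flux}

Take $\theta=T_k$ in \eqref{eq:FG}. Then $F_\delta$ is bounded in $L^\infty$, $G_\delta$ in $L^2$, and $\partial_tF_\delta$ in $L^2_tH^{-1}_x$. So $F_\delta\to\overline F$ and $\cR F_\delta\to\cR\overline F$ in $C_tH^{-1}_x$, while $\nabla\Delta^{-1}F_\delta\to\nabla\Delta^{-1}\overline F$ locally uniformly.

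It follows that the products of $\tilde\chi\bu_\delta$ with $F_\delta$ and with $\cR F_\delta$ converge to the products of the limits. In particular $\partial_t\overline F+\Div(\overline F\bu)=\overline G$. By \eqref{eq:comm},
\[
[\tilde\chi\bu_\delta,\cR]F_\delta+\nabla\Delta^{-1}G_\delta\rightharpoonup[\tilde\chi\bu,\cR]\overline F+\nabla\Delta^{-1}\overline G\quad\text{in }L^2_tH^{1-\sigma/2}_x.
\]
In view of \eqref{eq:mstrong}, the right-hand side of \eqref{eq:test} for the approximations converges to the right-hand side of \eqref{eq:test} for the limit. Hence the left-hand sides converge too.

Integration by parts gives
\[
\iint\chi\,\bS:\cR F=(\lambda+2\mu)\iint\chi F\Div\bu+\mu\iint\big(F\,\bu\cdot\nabla\chi-\bu\cdot(\cR F)\nabla\chi\big),
\]
and the last integral passes to the limit. As $\chi$ is arbitrary, a.e.\ in $Q$ we have
\begin{equation}\label{eq:flux}
a\Big(\overline{\varrho^\gamma T_k(\varrho)}-\overline{\varrho^\gamma}\;\overline{T_k(\varrho)}\Big)=(\lambda+2\mu)\Big(\overline{T_k(\varrho)\Div\bu}-\overline{T_k(\varrho)}\Div\bu\Big).
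\end{equation}

\subsection{Renormalized solutions}

We follow \cite{Fe}. The bracket on the left of \eqref{eq:flux} is the sum of the weak limit of
\[
(\varrho_\delta^\gamma-\varrho^\gamma)\big(T_k(\varrho_\delta)-T_k(\varrho)\big)\ge|T_k(\varrho_\delta)-T_k(\varrho)|^{\gamma+1}
\]
and of $(\overline{\varrho^\gamma}-\varrho^\gamma)(T_k(\varrho)-\overline{T_k(\varrho)})$. The latter is nonnegative, because $z^\gamma$ is convex and $T_k$ is concave.

The integral of the right-hand side of \eqref{eq:flux} over $Q$ is at most $c\limsup_\delta\|T_k(\varrho_\delta)-T_k(\varrho)\|_{L^2}$. For fixed $k$ the truncations are bounded, so a neighbourhood of $\partial Q$ of small measure contributes arbitrarily little to these norms. Since $\gamma+1>2$, we conclude that
\begin{equation}\label{eq:osc}
\sup_k\,\limsup_{\delta\to0}\|T_k(\varrho_\delta)-T_k(\varrho)\|_{L^{\gamma+1}((0,T_1)\times\R^3)}\le c.
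\end{equation}

Passing to the limit in \eqref{eq:ren} gives, on $(-1,T_1)\times\R^3$,
\[
\partial_t\overline{T_k(\varrho)}+\Div\big(\overline{T_k(\varrho)}\,\bu\big)+\overline{(\varrho T_k'(\varrho)-T_k(\varrho))\Div\bu}=0.
\]
The function $\overline{T_k(\varrho)}$ is bounded and $\bu$ has a Sobolev extension. So this equation can be renormalized \cite{DL} with any $\theta$ such that $\theta(0)=0$ and $\theta'=0$ on some interval $[z_0,\infty)$. The last term then contributes an error whose $L^1$-norm is at most
\[
c\limsup_{\delta\to0}\|\varrho_\delta T_k'(\varrho_\delta)-T_k(\varrho_\delta)\|_{L^2(\{t>0,\ \overline{T_k(\varrho)}\le z_0\})}.
\]
The function inside the norm is $O(k^{1-\gamma})$ in $L^1$. On the indicated set it is bounded by $|T_k(\varrho_\delta)-\overline{T_k(\varrho)}|+z_0$, and hence in $L^{\gamma+1}$ by \eqref{eq:osc}. By interpolation the error tends to zero as $k\to\infty$. Since $\overline{T_k(\varrho)}\to\varrho$ in $L^1$, we obtain \ref{O2}.

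\subsection{Strong convergence of the density}

Let $\mathcal L_k(z)=z\int_1^zT_k(\tau)\tau^{-2}\dd\tau$, so that $z\mathcal L_k'-\mathcal L_k=T_k$. This function is affine for large $z$ and equals $z\log z$ for $z\le k$. We may use it in \eqref{eq:ren}, by taking $\mathcal L_k(\cdot+\varepsilon)-\mathcal L_k(\varepsilon)$ and letting $\varepsilon\to0$.

Subtract the equations for $\varrho_\delta$ and $\varrho$, integrate over $\R^3$, and let $\delta\to0$. The initial densities converge strongly, and both sides of \eqref{eq:flux} are nonnegative. Hence, for a.e.\ $t$,
\begin{align*}
\int_{\R^3}\big(\overline{\mathcal L_k(\varrho)}-\mathcal L_k(\varrho)\big)(t)&=\int_0^t\int_{\R^3}\big(T_k(\varrho)\Div\bu-\overline{T_k(\varrho)\Div\bu}\big)\\
&\le\int_0^t\int_{\R^3}\big(T_k(\varrho)-\overline{T_k(\varrho)}\big)\Div\bu.
\end{align*}
As $k\to\infty$, the difference $T_k(\varrho)-\overline{T_k(\varrho)}$ tends to zero in $L^1$, and by \eqref{eq:osc} also in $L^2$. Thus $\int(\overline{\varrho\log\varrho}-\varrho\log\varrho)\le0$. Strict convexity gives $\varrho_\delta\to\varrho$ in measure, and so $\overline{\varrho^\gamma}=\varrho^\gamma$.

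\subsection{The coupled momentum equation}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:low}]
By a diagonal argument, all of the above holds along one sequence for every $T_1<T_*$. We have shown \eqref{eq:energy}, \ref{O1} and \ref{O2}, and $T_*$ has the stated property by its definition.

The matrices $\varrho_\delta\bu_\delta\otimes\bu_\delta+P_\delta\Id$ are positive semidefinite and bounded in $L^\infty_tL^1_x$. Their weak$^*$ limit in the sense of measures charges no time slice. It equals $\varrho\bu\otimes\bu+a\varrho^\gamma\Id$ inside the moving domain and vanishes outside its closure. Let $\mathfrak r$ be its restriction to
\[
\Sigma=\{(t,x):0\le t<T_*,\ x\in\partial\Omega_{\eta(t)}\}.
\]
Let $(b,\bphi)$ be as in \ref{O3}. By a partition of unity in time, we may assume that both are supported in one chart. Put $\mathcal Eb=\omega\,b(t,y(x))\,\nu$.

The field $\mathcal Eb$ is smooth and has trace $b\nu$ on every $\partial\Omega_{\eta_\delta}$. So $(b,\mathcal Eb)$ is a test pair for all small $\delta$. The shell terms are linear, the initial data converge, and $\bm_\delta$, $\bS_\delta$, $\varrho_\delta$ converge weakly on $\R^3$. Hence
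\begin{equation}\label{eq:ext}
\mathcal M(b,\mathcal Eb)+\int\nabla(b\nu):\mathrm d\mathfrak r=0.
\end{equation}
In the same way, $\mathcal M(0,\boldsymbol\psi)=0$ for smooth $\boldsymbol\psi$ which vanish near $\Sigma$. By mollification this extends to Lipschitz $\boldsymbol\psi$ which vanish near $\Sigma$.

Now $\boldsymbol\psi=\bphi-\mathcal Eb$ is Lipschitz and vanishes on $\Sigma$. The truncations $\psi_i^\varepsilon=\operatorname{sign}(\psi_i)(|\psi_i|-\varepsilon)_+$ vanish near $\Sigma$ and converge uniformly to $\psi_i$. Their derivatives converge boundedly and almost everywhere. Since all fluxes are integrable, $\mathcal M(0,\bphi-\mathcal Eb)=0$. Adding \eqref{eq:ext} gives \eqref{eq:defect}, which proves Theorem~\ref{thm:low}.

Finally, let $\gamma>\frac32$ and $T_1<T_*$. For fixed $h$, a sufficiently small open neighbourhood of $\Sigma\cap\{t<T_1\}$ meets $Q_\delta$ only in the layer $L_h(\eta_\delta)$, once $\delta$ is small. Proposition~\ref{prop:bdry} gives $\tr\mathfrak r(\{t<T_1\})\le ch^\alpha$ for all small $h$. Thus $\mathfrak r=0$ and \ref{O3} holds. The bound \eqref{eq:global} follows from Proposition~\ref{prop:higher} and Fatou's lemma. This proves Theorem~\ref{thm:main}.
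\end{proof}

\end{document}
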